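\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}

\title{Hypergraphs without a simplex:\\ a proof of the Erd\H{o}s--Chv\'atal conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{$d$-simplex} consists of $d+1$ sets that have no common element, although every $d$ of them do. In 1974 Chv\'atal, extending a question of Erd\H{o}s, conjectured that for $k\ge d+1\ge 3$ and $n\ge k(d+1)/d$, an $n$-vertex $k$-uniform hypergraph with no $d$-simplex has at most $\binom{n-1}{k-1}$ edges, and that only a star attains this bound. We prove the conjecture for all $n$, $k$ and $d$. The simplex that we find spans at most $2k$ vertices, and a further edge meets all of its $d$-wise intersections. Hence we also obtain the simplex-cluster conjecture of Keevash and Mubayi and the strong simplex conjecture of Mubayi and Ramadurai in their full range. The proof combines a weight function on the shadow with Katona's circle method.
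\end{abstract}

\section{Results and history of simplices}

Many extremal problems for $k$-uniform hypergraphs (\emph{$k$-graphs}) are expected to have the same answer as the Erd\H{o}s--Ko--Rado theorem~\cite{EKR}. The extremal example in that theorem is the \emph{star}, which consists of all $\binom{n-1}{k-1}$ sets of size $k$ through one of the $n$ vertices. We identify a hypergraph with its set of edges.

Sets $A_0,\dots,A_d$ form a \emph{$d$-simplex} if
\[
\bigcap_{l=0}^d A_l=\emptyset\qquad\text{and}\qquad \bigcap_{l\ne i}A_l\ne\emptyset\quad\text{for } i=0,\dots,d.
\]
A star contains no simplex. A $1$-simplex is a pair of disjoint nonempty sets, so the Erd\H{o}s--Ko--Rado theorem deals with $d=1$. Erd\H{o}s~\cite{Erdos} asked about $d=2$, and Chv\'atal formulated the general problem.

\begin{conj}[Erd\H{o}s--Chv\'atal~\cite{Chvatal}]\label{conj:EC}
Let $k\ge d+1\ge3$ and $n\ge k(d+1)/d$. If $\cF$ is an $n$-vertex $k$-graph with no $d$-simplex, then $|\cF|\le\binom{n-1}{k-1}$, with equality only for a star.
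\end{conj}

Chv\'atal~\cite{Chvatal} settled the case $k=d+1$, and Frankl~\cite{Frankl76} the range $n<kd/(d-1)$. Frankl and F\"uredi~\cite{FF} proved the conjecture for $n>n_0(k)$, and Mubayi and Verstra\"ete~\cite{MV} proved it for $d=2$. Keevash and Mubayi~\cite{KM} treated the case when $k/n$ is bounded away from $0$ and $n/2-k$ is large. The strongest results known to us are those of Keller and Lifshitz~\cite{KL}, for $n>n_0(d)$, and of Currier~\cite{Currier}, for $d\ge3$ and $n\ge 2k-d+2$. They leave open the range $kd/(d-1)\le n<2k-d+2$ when $n$ is not large in terms of $d$.

Two strengthenings have been proposed. A $d$-simplex of $k$-sets is a \emph{$d$-simplex-cluster} if its union has at most $2k$ elements. A \emph{strong $d$-simplex} is a $d$-simplex $A_0,\dots,A_d$ together with a set $A$ that meets $\bigcap_{l\ne i}A_l$ for every $i$.

\begin{conj}\label{conj:strong}
For $k\ge d+1\ge3$ and $n>k(d+1)/d$, the conclusion of Conjecture~\ref{conj:EC} holds under either of the following weaker assumptions:
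\begin{itemize}
\item[(a)] \textup{(Keevash and Mubayi~\cite{KM})} $\cF$ has no $d$-simplex-cluster;
\item[(b)] \textup{(Mubayi and Ramadurai~\cite{MR})} $\cF$ has no strong $d$-simplex.
\end{itemize}
\end{conj}

Part (a) was proved for $n>n_0(d)$ by Lifshitz~\cite{Lifshitz}, and for $d\ge3$ and $n\ge2k-d+2$ by Currier~\cite{Currier}. Part (b) was proved for $k=d+1$ by Feng and Liu~\cite{FL}, and for $k\ge d+2$ and $n>n_0(k)$ by Jiang, Pikhurko and Yilma~\cite{JPY}. Our main theorem contains Conjecture~\ref{conj:EC} and both parts of Conjecture~\ref{conj:strong}.

\begin{thm}\label{main}
Let $k\ge d+1\ge3$ and $n\ge k(d+1)/d$. Let $\cF$ be an $n$-vertex $k$-graph with $|\cF|\ge\binom{n-1}{k-1}$ that is not a star. Then $\cF$ contains a strong $d$-simplex whose $d+2$ edges span at most $2k$ vertices.
\end{thm}

The proof uses the weight method of Frankl and F\"uredi~\cite{FF}, in which every $(k-1)$-set shares its weight equally among the edges containing it. We follow the way F\"uredi, Jiang, Kostochka, Mubayi and Verstra\"ete~\cite{FJKMV} apply it to tight trees: first find a trunk among edges of small weight, then use the small weight to attach leaves. Here the trunk consists of $q$ edges whose intersection $J$ has size $j=d+2-q$. If one of these edges has small weight on $J$, we can attach $j$ leaves to it, each omitting one vertex of $J$. The leaves and the other $q-1$ edges form the simplex.

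The case $q=2$, $j=d\ge3$ of this plan is essentially Currier's argument~\cite{Currier}, which is the closest earlier work. There are three additions here. We allow trunks of any size. We prove a sharper inequality on the circle for $j=2$, where the plain weight count falls short. Finally, we find the extra edge of a strong simplex when $n<kd/(d-1)$.

Section~\ref{sec:covers} restates the theorem for complements, Section~\ref{sec:prelim} contains the tools, and Sections~\ref{sec:main} and~\ref{sec:dense} contain the proof.

\section{Simplices and covers}\label{sec:covers}

Let $V$ be the vertex set, and put
\[
m=n-k,\qquad \cG=\{V\setminus A: A\in\cF\}.
\]
Then $\cG$ is an $m$-graph, and the assumptions on the parameters become $d\ge2$ and $m+d+1\le n\le(d+1)m$. In particular $m\ge2$.

A \emph{cover} is a sequence of $d+1$ edges $G_0,\dots,G_d$ of $\cG$ with union $V$. The \emph{private part} of $G_i$ is $P_i=V\setminus\bigcup_{l\ne i}G_l$. The cover is \emph{centered} if there is an edge $G\in\cG$ such that
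\begin{equation}\label{eq:center}
P_i\not\subseteq G\ \text{ for all } i,\qquad\text{and}\qquad |G\cap G_0\cap\dots\cap G_d|\ge 2m-n .
\end{equation}
The first condition forces each $P_i$ to be nonempty, and it says that the complements of $G_0,\dots,G_d$ and $G$ form a strong $d$-simplex. The second says that these complements span at most $2k$ vertices; it is vacuous when $n\ge2m$. Call $\cG$ \emph{trivial} if it consists of all $m$-sets avoiding some vertex, that is, if $\cF$ is a star. Theorem~\ref{main} is therefore equivalent to the following statement.

\medskip\noindent
{\bf Theorem~\ref{main}$'$.} {\em Let $d\ge2$ and $m+d+1\le n\le(d+1)m$. If an $n$-vertex $m$-graph $\cG$ has at least $\binom{n-1}{m}$ edges and no centered cover, then $\cG$ is trivial.}
\medskip

We quote one result without proof, and use it only in Section~\ref{sec:dense}.

\begin{thm}[Frankl~\cite{Frankl76,Frankl87}]\label{thm:Frankl}
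Let $d\ge2$ and $n\ge k(d+1)/d$. If any $d+1$ edges of an $n$-vertex $k$-graph $\cF$ have a common vertex, then $|\cF|\le\binom{n-1}{k-1}$, with equality only for a star.
\end{thm}

\section{Notation and preliminaries}\label{sec:prelim}

From now on $\cG$ satisfies the hypotheses of Theorem~\ref{main}$'$, and $k=n-m$. We write $G+a$ for $G\cup\{a\}$ and $G-b$ for $G\setminus\{b\}$. An $m$-subset of $V$ that is not an edge is \emph{missing}, and $\cM$ is the family of missing sets. Thus
\begin{equation}\label{eq:missing}
|\cM|\le\binom{n-1}{m-1}=\frac mk\binom{n-1}{m}.
\end{equation}

For an $(m+1)$-set $U$, let $\deg(U)$ be the number of edges of $\cG$ contained in $U$. This is the degree in $\cF$ of the $(k-1)$-set $V\setminus U$. For $G\in\cG$ and $a\notin G$, define
\[
w(G,a)=\frac{m+1-\deg(G+a)}{m\cdot\deg(G+a)},\qquad w(G)=\sum_{a\notin G}w(G,a).
\]
This is the weight $1/\deg$ of~\cite{FF,FJKMV}, shifted and rescaled to vanish at full degree. It is nonnegative, and for the degrees $1$, $2$ and $m+1$ it equals $1$, $\frac{m-1}{2m}$ and $0$, respectively.

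\begin{prop}\label{prop:weight}
$\displaystyle\sum_{G\in\cG}w(G)\le\frac km|\cM|$.
\end{prop}

\begin{proof}
Fix an $(m+1)$-set $U$ of positive degree. The pairs $(G,a)$ with $G+a=U$ have total weight $(m+1-\deg(U))/m$, which is $1/m$ times the number of missing subsets of $U$. Each missing set lies in $k$ sets of size $m+1$.
\end{proof}

For $G\in\cG$ and $b\in G$, let
\[
X(G)=\{a\notin G:\deg(G+a)=1\},\qquad
S_b(G)=\{a\notin G:\deg(G+a)=2,\ G+a-b\in\cG\}.
\]
For a fixed $G$ these sets are pairwise disjoint.

Let $J\subseteq V$ have size $j$, where $2\le j\le d+1$, and put $q=d+2-j$. An edge $G$ is \emph{$J$-active} if there are edges $H_2,\dots,H_q$ with
\[
G\cup H_2\cup\dots\cup H_q=V\setminus J.
\]
For $q=1$ this means $G=V\setminus J$. The next proposition is the step that attaches the leaves.

\begin{prop}\label{prop:leaves}
Suppose that $n-j>(q-1)m$ and $G$ is $J$-active. Then $J$ meets $X(G)$, or $J\subseteq S_b(G)$ for some $b\in G$.
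\end{prop}

\begin{proof}
Suppose not. Then the sets $\{b\in G:G+a-b\in\cG\}$, for $a\in J$, are nonempty and are not all equal to the same singleton. Since $j\ge2$, we can choose vertices $b_a\in G$, not all equal, such that $G_a=G+a-b_a$ is an edge for each $a\in J$. The union of the $G_a$ is $G\cup J$. So the $j+q-1=d+1$ edges $G_a$ $(a\in J)$ and $H_2,\dots,H_q$ form a cover.

The private part of $G_a$ contains $a$, and $a\notin G$. Since $n-j>(q-1)m$, each $H_i$ has a vertex that lies neither in $G$ nor in another $H_l$. This vertex is outside $J$, so it belongs to the private part of $H_i$. Thus $G$ contains no private part.

It remains to check the second condition in~\eqref{eq:center}. If $q\ge3$, then $n>2m$ and it is vacuous. If $q=2$, then $|G\cap H_2|=2m-n+j$, and if $q=1$, then $|G|=2m-n+j$. In both cases deleting the at most $j$ vertices $b_a$ leaves at least $2m-n$ vertices common to all $d+2$ edges. So the cover is centered, a contradiction.
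\end{proof}

To treat the case of equality, we name three kinds of edges. An edge $G$ has
\begin{itemize}
\item \emph{type 0} if $\deg(G+a)=m+1$ for all $a\notin G$;
\item \emph{type 1} if $\deg(G+x)=1$ for one $x\notin G$, and $\deg(G+a)=m+1$ for all other $a\notin G$;
\item \emph{type 2} if $S_b(G)=V\setminus G$ for some $b\in G$.
\end{itemize}

\begin{prop}\label{prop:equality}
If $\sum_{G\in\cG}w(G)=|\cG|=\binom{n-1}{m}$ and every edge has type 0, 1 or 2, then $\cG$ is trivial.
\end{prop}

\begin{proof}
Suppose first that some edge $G$ has type 1, with $X(G)=\{x\}$. Let $G'=G+a-y$, where $a\notin G+x$ and $y\in G$. The set $G'+y=G+a$ has degree $m+1\ge3$, so $G'$ is an edge and does not have type~2. The set $G'+x$ contains the missing set $G+x-y$. Hence $G'$ has type 1 and $X(G')=\{x\}$. Any $m$-subset of $V-x$ can be reached from $G$ by such exchanges, so all of them are edges, and $\cG$ is trivial.

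Now suppose that no edge has type 1. If $G$ has type 0, then as above every set $G+a-y$ is an edge that does not have type 2, so it has type 0. Repeating this shows that all $m$-sets are edges, which is false. So all edges have type 2 and weight $k(m-1)/(2m)$. The average weight is $1$, and therefore $(k-2)(m-1)=2$. Thus $(k,m)$ is $(3,3)$ or $(4,2)$, and $|\cG|=10$.

An edge of type 2 contains an $(m-1)$-set $T=G-b$ all of whose $k+1$ supersets of size $m$ are edges. As $|\cG|>k+1$, there are two distinct such sets $T,T'$. We have $m\le|T\cup T'|\le2m-2\le m+1$. An $(m+1)$-set containing $T\cup T'$ contains two edges through $T$ and two through $T'$, and at most one through both. So its degree is at least $3$, which is impossible when all edges have type 2.
\end{proof}

\section{Proof of Theorem~\ref{main}$'$ for $n\le dm$}\label{sec:main}

Let $j$ be the largest integer in $\{2,\dots,d+1\}$ such that $n-j\le(d+2-j)m$. It exists because $j=2$ satisfies this inequality. Put
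\[
q=d+2-j,\qquad N=n-j,\qquad
\eps=\begin{cases}1&\text{if } j=2,\\ 0&\text{if } j\ge3.\end{cases}
\]
If $j=d+1$, then $k=j$, $q=1$ and $N=m$. If $j\le d$, then $q\ge2$ and
\begin{equation}\label{eq:range}
(q-1)m+2\le N\le qm-2\eps .
\end{equation}
The lower bound comes from the maximality of $j$, and for $j=2$ the upper bound is the assumption $n\le dm$. In either case Proposition~\ref{prop:leaves} applies to all $j$-sets $J$. We also have
\begin{equation}\label{eq:small}
m\ge4\ \text{ and }\ k\ge4\quad\text{if } j=2,\qquad\qquad j\cdot\frac{m-1}{2m}\ge1\quad\text{if } j\ge3.
\end{equation}
The first statement follows from~\eqref{eq:range}, since $k-2=N-m$ when $j=2$. The second could fail only for $j=3$ and $m=2$. But in that case $d\ge3$ gives $n\ge2d+1$ by~\eqref{eq:range}, and $d=2$ gives $n=5$; both contradict $n\le dm$.

We first show that there are many active edges. Assume $j\le d$. Given an ordering $x_1,\dots,x_n$ of $V$, let $J=\{x_{N+1},\dots,x_n\}$, and place $x_1,\dots,x_N$ on a circle. The \emph{arcs} are the sets $I_i=\{x_{i-m+1},\dots,x_i\}$ for $1\le i\le N$, with indices modulo $N$. The arc $I_i$ is \emph{exposed} if $I_{i-1}$ or $I_{i+1}$ is missing. Define
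\[
\val(I_i)=\begin{cases}
1&\text{if $I_i$ is a $J$-active edge and is not exposed},\\
1-\eps/m&\text{if $I_i$ is a $J$-active edge and is exposed},\\
0&\text{otherwise.}
\end{cases}
\]
The following lemma uses Katona's circle~\cite{Katona} and the division into residue classes from Frankl's proof of the bound in Theorem~\ref{thm:Frankl}. For $q=2$ and $\eps=0$ it is the circle form of an inequality used by Borg~\cite{Borg} and by Currier~\cite{Currier}.

\begin{lem}\label{lem:circle}
If exactly $s$ arcs are missing, then $\displaystyle\sum_{i=1}^N\val(I_i)\ge N\Bigl(1-\frac sm\Bigr)$.
\end{lem}

\begin{proof}
Suppose first that all $N-s$ arcs in $\cG$ are $J$-active. At most $2s$ arcs are exposed, so the sum is at least $N-s-2s/m$. This is enough, because $N\ge m+2$.

Otherwise, after a rotation, we may assume that $I_N$ is an edge that is not $J$-active. For $1\le r\le m$ let
\[
\mathcal C_r=\{I_i:1\le i\le N-1,\ i\equiv r \pmod m\}.
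\]
By~\eqref{eq:range}, each class has $q-1$ or $q$ arcs. Let $s_r$ be the number of missing arcs in $\mathcal C_r$, and call $\mathcal C_r$ \emph{full} if $s_r=0$. Let $f$ be the number of full classes, and put $e_r=\max\{s_r-1,0\}$ and $e=\sum_re_r$. Since $\sum_r s_r=s$,
\begin{equation}\label{eq:full}
f=m-s+e.
\end{equation}

If $\mathcal C_r$ has only $q-1$ arcs, then $r+(q-2)m\ge N-m$. Its arcs then contain $x_1,\dots,x_{N-m}$, so together with $I_N$ they have union $V\setminus J$. As $I_N$ is not $J$-active, such a class is not full. Hence a full class has $q$ arcs. They occupy $qm\ge N$ consecutive positions, so their union is $V\setminus J$ and all of them are $J$-active.

Because $I_0=I_N$ is an edge, a missing neighbor of an arc of $\mathcal C_r$ lies in $\mathcal C_{r-1}$ or $\mathcal C_{r+1}$, with subscripts modulo $m$. So $\mathcal C_r$ has at most $s_{r-1}+s_{r+1}\le2+e_{r-1}+e_{r+1}$ exposed arcs, and the full classes together have at most $2f+2e$ exposed arcs. By~\eqref{eq:range} and~\eqref{eq:full},
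\[
\sum_{i=1}^N\val(I_i)\ge qf-\frac{\eps(2f+2e)}m\ge\frac{Nf-2e}{m}=\frac{N(m-s)+(N-2)e}{m}\ge N\Bigl(1-\frac sm\Bigr).\qedhere
\]
\end{proof}

Now choose the ordering uniformly at random, and for $G\in\cG$ let
\[
\varphi(G)=\mathbb E\bigl[\val(I_m)\mid I_m=G\bigr].
\]
Each arc is a uniformly random $m$-subset of $V$, so $\mathbb E[s]\le Nm/n$ by~\eqref{eq:missing}. All arcs have the same expected value, and Lemma~\ref{lem:circle} gives $\mathbb E[\val(I_m)]\ge1-N/n=j/n$. Hence
\begin{equation}\label{eq:lower}
\sum_{G\in\cG}\varphi(G)\ge\frac jn\binom nm=\frac jk\binom{n-1}{m}.
\end{equation}
In the remaining case $j=d+1=k$ we set $\varphi(G)=1$ for every edge, and~\eqref{eq:lower} holds by the assumption on $|\cG|$.

The next lemma bounds $\varphi$ by the weight.

\begin{lem}\label{lem:upper}
Every edge $G$ satisfies $\varphi(G)\le\frac jk\,w(G)$. If equality holds, then $G$ has type 0, 1 or 2.
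\end{lem}

\begin{proof}
Write $X=X(G)$ and $S_b=S_b(G)$.

\medskip\noindent
{\bf Case 1:} $j\ge3$. Here $\varphi(G)$ is the proportion of $j$-sets $J\subseteq V\setminus G$ for which $G$ is $J$-active. For each such $J$, Proposition~\ref{prop:leaves} and~\eqref{eq:small} give $\sum_{a\in J}w(G,a)\ge1$. The average of this sum over all $j$-subsets of $V\setminus G$ is $\frac jk w(G)$, which proves the inequality.

If equality holds, then $\sum_{a\in J}w(G,a)$ is $1$ whenever $G$ is $J$-active and $0$ otherwise. If there is a vertex $x\in X$, then considering the sets $J$ through $x$ shows that $w(G,a)=0$ for all $a\ne x$, so $G$ has type 1. If $X=\emptyset$ and $w(G,a)>0$ for some $a$, then $G$ is $J$-active for every $J$ through $a$. By Proposition~\ref{prop:leaves}, all these $J$ lie in the unique set $S_b$ containing $a$, so $G$ has type 2. Otherwise $G$ has type 0.

\medskip\noindent
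{\bf Case 2:} $j=2$. For a pair $J\subseteq V\setminus G$, let $\psi(J)$ be the expectation of $\val(I_m)$ given that $I_m=G$ and $\{x_{n-1},x_n\}=J$. Then $\binom k2\varphi(G)=\sum_J\psi(J)$. By Proposition~\ref{prop:leaves}, $\psi(J)=0$ unless $J$ meets $X$ or lies in some $S_b$. Since $\psi\le1$,
\begin{equation}\label{eq:X}
\sum_{J\cap X\ne\emptyset}\psi(J)\le(k-1)|X|=(k-1)\sum_{a\in X}w(G,a),
\end{equation}
and the inequality is strict if $|X|\ge2$.

Fix $b$ with $t=|S_b|\ge1$, and consider a pair $J\subseteq S_b$. The neighbors of the arc $I_m=G$ are
\[
I_{m+1}=G+x_{m+1}-x_1\qquad\text{and}\qquad I_{m-1}=G+x_N-x_m.
\]
At least one of $x_1,x_m$ differs from $b$. So if $x_{m+1}$ and $x_N$ both lie in $S_b$, then $I_m$ is exposed. Each of $x_{m+1},x_N$ is uniformly distributed on the $k-2$ vertices outside $G\cup J$, and $k-t$ of these vertices are not in $S_b$. Thus $I_m$ fails to be exposed with probability at most $2(k-t)/(k-2)$, and
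\[
\psi(J)\le\frac{m-1}{m}+\frac{2(k-t)}{m(k-2)}.
\]
Either $t=k$ or $t-1\le k-2$, so summing over the $\binom t2$ pairs gives
\begin{equation}\label{eq:S}
\sum_{J\subseteq S_b}\psi(J)\le\frac t{2m}\bigl((t-1)(m-1)+2(k-t)\bigr)\le\frac{t(k-1)(m-1)}{2m}=(k-1)\sum_{a\in S_b}w(G,a).
\end{equation}
The second inequality uses $m\ge4$, and it is strict unless $t=k$.

Adding~\eqref{eq:X} and~\eqref{eq:S} for all $b$ yields $\binom k2\varphi(G)\le(k-1)w(G)$, as required. If equality holds, then $|X|\le1$, every nonempty $S_b$ equals $V\setminus G$, and $w(G,a)=0$ for each $a$ outside $X\cup\bigcup_bS_b$. So $G$ has type 0, 1 or 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}$'$ for $n\le dm$]
Using in turn~\eqref{eq:lower}, Lemma~\ref{lem:upper}, Proposition~\ref{prop:weight} and~\eqref{eq:missing}, we get
\[
\binom{n-1}{m}\le\frac kj\sum_{G\in\cG}\varphi(G)\le\sum_{G\in\cG}w(G)\le\frac km|\cM|\le\binom{n-1}{m}.
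\]
So equality holds throughout. In particular $\sum_Gw(G)=|\cG|=\binom{n-1}{m}$, and every edge attains equality in Lemma~\ref{lem:upper}. By Proposition~\ref{prop:equality}, $\cG$ is trivial.
\end{proof}

\section{Proof of Theorem~\ref{main}$'$ for $n>dm$}\label{sec:dense}

In this range no $d$ edges have union $V$, so all private parts of a cover are nonempty. Theorem~\ref{thm:Frankl} therefore provides a simplex, and the task is to make it strong. We use weights again, this time on the $(m-1)$-subsets of the edges.

\begin{proof}[Proof of Theorem~\ref{main}$'$ for $n>dm$]
Suppose that $\cG$ is not trivial. By Theorem~\ref{thm:Frankl} it has a cover. Since $n>2m$, the second condition in~\eqref{eq:center} is vacuous. No cover is centered, so
\begin{equation}\label{eq:private}
\text{\em for every cover, each edge of $\cG$ contains one of its private parts.}
\end{equation}
An edge containing $P_i$ can take the place of $G_i$ in the cover. Hence every edge belongs to some cover.

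\medskip\noindent
{\bf Case 1:} No cover has two private parts of size one. For an $(m-1)$-set $D$, let $c(D)$ be the number of edges containing $D$, and let $\mathcal D$ be the family of those $D$ with $c(D)\in\{1,2\}$.

Take any edge $G_0$ and a cover $G_0,\dots,G_d$ containing it, and let $u\in P_0$. An edge $G_0-u+v$ with $v\notin G_0$ does not contain $P_0$, so by~\eqref{eq:private} it contains some $P_i$ with $i\ge1$. As $P_i$ is disjoint from $G_0$, we must have $P_i=\{v\}$. Consequently, if none of $P_1,\dots,P_d$ is a singleton, then $c(G_0-u)=1$. Otherwise exactly one of them is a singleton, $|P_0|\ge2$, and $c(G_0-u)\le2$ for every $u\in P_0$. In both situations
\[
\sum_{D\in\mathcal D,\ D\subset G_0}\frac1{c(D)}\ge1.
\]
Summing over $G_0\in\cG$ gives $|\mathcal D|\ge|\cG|$. Each $D\in\mathcal D$ lies in $k+1$ sets of size $m$, and at least $k-1$ of them are missing. So $(k-1)|\cG|\le m|\cM|$. But $k-1\ge m$, and $|\cM|<|\cG|$ by~\eqref{eq:missing}. This is a contradiction.

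\medskip\noindent
{\bf Case 2:} Some cover has $P_0=\{u\}$ and $P_1=\{v\}$. The $d$ edges other than $G_0$ have union $V-u$, so $n=dm+1$ and they partition $V-u$. Likewise the edges other than $G_1$ partition $V-v$. Therefore $G_0=C+u$ and $G_1=C+v$, where $C,G_2,\dots,G_d$ partition $V\setminus\{u,v\}$, and $P_i=G_i$ for $i\ge2$. By~\eqref{eq:private}, the only edges avoiding both $u$ and $v$ are $G_2,\dots,G_d$.

Suppose that $D\subseteq V\setminus\{u,v\}$ and both $D+u$ and $D+v$ are edges. Then $D+u,G_1,\dots,G_d$ is a cover, with private parts $\{u\}$ and $G_i\setminus D$ for $1\le i\le d$. These parts are nonempty and disjoint from $D$. By~\eqref{eq:private} one of them lies in $D+v$, so $G_1\setminus D=\{v\}$ and $D=C$.

Counting separately the edges that contain both, exactly one, or neither of $u$ and $v$, we obtain
\begin{equation}\label{eq:count}
\binom{n-1}{m}\le|\cG|\le\binom{n-2}{m-2}+\left(\binom{n-2}{m-1}+1\right)+(d-1)=\binom{n-1}{m-1}+d.
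\end{equation}
Hence $\frac{k-m}{m}\binom{n-1}{m-1}\le d$. For $d\ge3$ this is false, because $k-m>m$ and $\binom{n-1}{m-1}\ge n-1>d$. For $d=2$ it reads $\frac1m\binom{2m}{m-1}\le2$, which is false for $m\ge3$.

So $d=m=2$ and $n=5$, and equality holds in~\eqref{eq:count}. Write $C=\{z\}$ and $G_2=\{x,y\}$. Equality implies that $uv$ is an edge and that one of $xu,xv$ is an edge; by symmetry let it be $xu$. The cover $uv,uz,xy$ has private parts $\{v\}$, $\{z\}$ and $\{x,y\}$. The edge $xu$ contains none of them, contrary to~\eqref{eq:private}.
\end{proof}

\section{Concluding remarks}

\begin{itemize}
\item Neither restriction on the parameters in Theorem~\ref{main} can be relaxed. If $k<n<k(d+1)/d$, then the complete $k$-graph has no $d$-simplex. If $k=d$, then a $d$-simplex is a complete $d$-graph on $d+1$ vertices. This is Tur\'an's hypergraph problem, where the extremal number has order $n^d$.

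\item For $n\ge kd/(d-1)$, the argument of Section~\ref{sec:main} uses the absence of centered covers only through Proposition~\ref{prop:leaves}. It therefore finds a strong simplex of a special form: $j\ge2$ of its edges differ from the extra edge $A$ in a single vertex. If also $n\ge2k-d$, then $j\ge d$.

\item The proof determines the case of equality, but we have not derived a stability theorem from it. Stability is known for fixed $k$ and large $n$~\cite{MR}. It would be interesting to know whether Lemmas~\ref{lem:circle} and~\ref{lem:upper} lead to a version that is uniform in $n$, $k$ and $d$.
\end{itemize}

{\small
\begin{thebibliography}{99}

\bibitem{Borg} P. Borg, A short proof of a cross-intersection theorem of Hilton, \emph{Discrete Math.} 309 (2009), 4750--4753.

\bibitem{Chvatal} V. Chv\'atal, An extremal set-intersection theorem, \emph{J. London Math. Soc.} (2) 9 (1974/75), 355--359.

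\bibitem{Currier} G. Currier, New results on simplex-clusters in set systems, \emph{Combinatorica} 41 (2021), 495--506.

\bibitem{Erdos} P. Erd\H{o}s, Topics in combinatorial analysis, in \emph{Proc. Second Louisiana Conf. on Combinatorics, Graph Theory and Computing} (1971), 2--20.

\bibitem{EKR} P. Erd\H{o}s, C. Ko and R. Rado, Intersection theorems for systems of finite sets, \emph{Quart. J. Math. Oxford} (2) 12 (1961), 313--320.

\bibitem{FL} M. Feng and X. J. Liu, Note on set systems without a strong simplex, \emph{Discrete Math.} 310 (2010), 1645--1647.

\bibitem{Frankl76} P. Frankl, On Sperner families satisfying an additional condition, \emph{J. Combin. Theory Ser. A} 20 (1976), 1--11.

\bibitem{Frankl87} P. Frankl, The shifting technique in extremal set theory, in \emph{Surveys in Combinatorics 1987}, London Math. Soc. Lecture Note Ser. 123, 81--110.

\bibitem{FF} P. Frankl and Z. F\"uredi, Exact solution of some Tur\'an-type problems, \emph{J. Combin. Theory Ser. A} 45 (1987), 226--262.

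\bibitem{FJKMV} Z. F\"uredi, T. Jiang, A. Kostochka, D. Mubayi and J. Verstra\"ete, Hypergraphs not containing a tight tree with a bounded trunk, \emph{SIAM J. Discrete Math.} 33 (2019), 862--873.

\bibitem{JPY} T. Jiang, O. Pikhurko and Z. Yilma, Set systems without a strong simplex, \emph{SIAM J. Discrete Math.} 24 (2010), 1038--1045.

\bibitem{Katona} G. O. H. Katona, A simple proof of the Erd\H{o}s--Chao Ko--Rado theorem, \emph{J. Combin. Theory Ser. B} 13 (1972), 183--184.

\bibitem{KM} P. Keevash and D. Mubayi, Set systems without a simplex or a cluster, \emph{Combinatorica} 30 (2010), 175--200.

\bibitem{KL} N. Keller and N. Lifshitz, The junta method for hypergraphs and the Erd\H{o}s--Chv\'atal simplex conjecture, \emph{Adv. Math.} 392 (2021), 107991.

\bibitem{Lifshitz} N. Lifshitz, On set systems without a simplex-cluster and the junta method, \emph{J. Combin. Theory Ser. A} 170 (2020), 105139.

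\bibitem{MR} D. Mubayi and R. Ramadurai, Simplex stability, \emph{Combin. Probab. Comput.} 18 (2009), 441--454.

\bibitem{MV} D. Mubayi and J. Verstra\"ete, Proof of a conjecture of Erd\H{o}s on triangles in set-systems, \emph{Combinatorica} 25 (2005), 599--614.

\end{thebibliography}
}

\end{document}
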